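\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm,hyperref}

\def\CC{\mathbb{C}}
\def\OO{\mathcal O}
\def\AA{\mathcal A}
\def\ZZ{\mathcal Z}
\def\HH{\mathcal H}
\def\mm{\mathfrak m}
\def\cc{\mathfrak c}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\ord}{ord}
\def\codim{\mathcal A_e\text{-}\mathrm{codim}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Mond's inequality holds up to a constant factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58K20, 32S30, 13H15}

\begin{abstract}
Let $f:(\CC^n,S)\to(\CC^{n+1},0)$ be a finitely determined map-germ in Mather's
nice dimensions. Mond conjectured that the $\AA_e$-codimension of $f$ is at most
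its image Milnor number $\mu_I(f)$. We prove that it is at most $C\mu_I(f)$, where
$C$ depends only on $n$. There is no restriction on the corank or on the number of
branches. It follows that the vanishing homology of the image bounds the
multiplicity and the order of determinacy of the germ.
\end{abstract}

\maketitle

\section{Introduction}

Two numbers measure how far a finitely determined map-germ
$f:(\CC^n,S)\to(\CC^{n+1},0)$ is from being stable. The first is its
$\AA_e$-codimension, the dimension of
\[
T^1f:=\theta(f)\big/\bigl(tf(\theta_{\CC^n,S})+\omega f(\theta_{\CC^{n+1},0})\bigr),
\]
which is the number of parameters in a miniversal unfolding. The second is
topological. In Mather's nice dimensions, that is, for $n\le14$, the germ has a
stable perturbation, whose image is homotopy equivalent to a wedge of $n$-spheres
(\cite{mond91}). The number of spheres is the \emph{image Milnor number}
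$\mu_I(f)$. By analogy with the inequality $\tau\le\mu$ for isolated complete
intersection singularities, Mond conjectured in \cite{mond91} that
\begin{equation}\label{conj}
\codim f\le\mu_I(f),
\end{equation}
with equality when $f$ is weighted homogeneous.

In corank 1 the image can be studied through the multiple point spaces $D^k(f)$
(\cite{goryunov-mond}). Alt{\i}nta\c s and Mond showed in \cite{altintas-mond}
that these are all encoded in submatrices of one matrix $\Lambda$, which presents
$f_*\OO_{\CC^n}$, and that this description breaks down in higher corank. In this
paper we restrict $\Lambda$ to arcs in the target, where it can be diagonalised
whatever the corank. This leads to \eqref{conj}, up to a constant, throughout the
nice dimensions. Write $e(\mathfrak a)$ for the Samuel multiplicity of an ideal
$\mathfrak a\subseteq\OO_{\CC^{n+1},0}$ of finite colength; it is $0$ for the unit
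ideal.

\begin{mainthm}
For each $n\le14$ there is a constant $C(n)$ such that every finitely
$\AA$-determined map-germ $f:(\CC^n,S)\to(\CC^{n+1},0)$, of any corank and with
any number of branches, satisfies
\[
\codim f\ \le\ e\bigl(\Fitt_0(T^1f)\bigr)\ \le\ C(n)\,\mu_I(f).
\]
\end{mainthm}

The proof is completed in Section \ref{sect-main}. It does not give the constant
$1$ of \eqref{conj}, and it says nothing about the case of equality.

The conjecture was proved for $n=1$ in \cite{mond95} and for $n=2$ in
\cite{dejong-vanstraten} and \cite{mond91}. Damon and Mond proved its analogue for
discriminants in \cite{damon-mond}, using the fact that the discriminant of a
stable map is a free divisor, which images generally are not. Fern\'andez de
Bobadilla, Nu\~no-Ballesteros and Pe\~nafort-Sanchis showed in \cite{bnp} that
\eqref{conj} follows if a certain Jacobian module is Cohen--Macaulay. Recently
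Rim\'anyi \cite{rimanyi} proved the conjecture for corank 1 germs
$(\CC^3,0)\to(\CC^4,0)$. For arbitrary germs, the closest earlier result is the
weak form of Gim\'enez Conejero and Nu\~no-Ballesteros \cite{weak}: if
$\mu_I(f)=0$ then $f$ is stable. We use this statement, and give an independent
proof of it in Appendix \ref{app}. We know of no published upper bound for
$\codim f$ by any function of $\mu_I(f)$ which covers all germs in some dimension
$n\ge3$.

Our argument does not need the Jacobian module to be Cohen--Macaulay. In its place
we use an inequality of Ma, Quy and Smirnov \cite{mqs} between multiplicity and
the colength of an integral closure. In Section \ref{sect-ideal} we apply it to
the graph of the gradient of $g^{1/m}$, where $g=\det\Lambda$ and $m$ depends only
on $n$. This produces an ideal $\cc$ of colength at most $m\mu_I(f)$. In Section
\ref{sect-arcs} we show that a power of $\cc$, with exponent depending only on
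$n$, is integral over $\Fitt_0(T^1f)$.

\section{Background}

Throughout, $1\le n\le14$ and $p=n+1$. We write $\OO_p=\OO_{\CC^p,0}$, with
maximal ideal $\mm$, and $\OO_n=\OO_{\CC^n,S}$. Our general reference is
\cite{book}.

\subsection{Stability and the image}

A germ $f:(\CC^n,S)\to(\CC^p,0)$ is stable if and only if $T^1f=0$, and then all
its unfoldings are trivial. It is finitely determined, or \emph{$\AA$-finite}, if
and only if the $\OO_p$-module $T^1f$ has finite length. In that case $f$ is
finite, and is stable over a punctured neighbourhood of $0$. In the nice
dimensions there are, for each $n$, only finitely many $\AA$-classes of stable
multi-germs, and each has a representative which is weighted homogeneous with
positive weights (\cite{matherVI}, \cite[Chapter 7]{book}). Moreover every
$\AA$-finite germ has a \emph{stabilisation}, that is, a one-parameter deformation
$f_t$ which is everywhere stable for $t\ne0$.

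Let $f$ be $\AA$-finite, with multiplicity $q=q(f):=\dim_\CC\OO_n/f^*\mm\,\OO_n$.
There is a minimal resolution
\begin{equation}\label{res}
0\to\OO_p^q\xrightarrow{\ \Lambda\ }\OO_p^q\to\OO_n\to0,
\end{equation}
and $g=\det\Lambda$ is a reduced equation of the image $X$
(\cite{mond-pellikaan}). The same construction, applied to an unfolding
$F(x,u)=(f_u(x),u)$, gives a function $G(y,u)=g_u(y)$ with $g_0=g$, such that
$g_u$ defines the image $X_u$ of $f_u$.

\begin{thm}[{\cite[Theorem 2.3]{siersma}, \cite{mond91}}]\label{siersma}
Let $f_t$ be a stabilisation of $f$. Then $\mu_I(f)$ is the sum of the Milnor
numbers of those critical points of $g_t$ which lie outside $X_t$ and tend to $0$
as $t\to0$.
\end{thm}

\begin{thm}[\cite{weak}; see Appendix \ref{app}]\label{weakform}
If $f$ is $\AA$-finite and unstable then $\mu_I(f)>0$.
\end{thm}

\subsection{Multiplicities}

We write $\ell$ for length and $\overline{\mathfrak a}$ for the integral closure
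of an ideal. Recall that $e(\overline{\mathfrak a})=e(\mathfrak a)$.

\begin{thm}[{\cite[Theorem 6]{mqs}}]\label{mqs}
If $A$ is a formally equidimensional Noetherian local ring and $\mathfrak q$ is
primary to its maximal ideal, then
$\ell(A/\overline{\mathfrak q})\le e(\mathfrak q)$.
\end{thm}

This applies to the local ring of any pure-dimensional analytic space. For an
$\mm$-primary ideal $\mathfrak a\subset\OO_p$ we also have
\begin{equation}\label{lech}
\ell(\OO_p/\mathfrak a)\le e(\mathfrak a)\le p!\,\ell(\OO_p/\mathfrak a).
\end{equation}
The first inequality holds because $\OO_p$ is Cohen--Macaulay, and the second is
due to Lech \cite{lech}.

\begin{lem}\label{lengthfitt}
If $M$ is an $\OO_p$-module of finite length then $\ell(M)\le e(\Fitt_0M)$.
\end{lem}

\begin{proof}
Assume $M\neq0$, and write $M=\OO_p^r/N$ with $N\subset\mm\OO_p^r$. The module $N$
has a reduction $N'$ with $r+p-1$ generators, and the ideal $I'$ of maximal minors
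of $N'$ is a reduction of $\Fitt_0M$ (\cite[Chapter 16]{huneke-swanson}). By
\cite{buchsbaum-rim} (see also \cite[Theorem 1.2]{clu}),
$\ell(\OO_p^r/N')=\ell(\OO_p/I')$. Hence
$\ell(M)\le\ell(\OO_p/I')\le e(I')=e(\Fitt_0M)$.
\end{proof}

\subsection{Arcs}

Put $V=\CC\{s\}$. An \emph{arc} is a germ $\gamma:(\CC,0)\to(\CC^p,0)$. It makes
$V$ an $\OO_p$-algebra, and $\ord_\gamma\mathfrak a$ denotes the order of the ideal
$\mathfrak aV$.

\begin{lem}\label{valuative}
Let $\mathfrak a,\mathfrak b\subset\OO_p$ be ideals, with $\mathfrak b$
$\mm$-primary, let $X$ be a hypersurface germ and let $\nu$ be a positive integer.
If $\ord_\gamma\mathfrak a\le\nu\ord_\gamma\mathfrak b$ for every arc $\gamma$ not
contained in $X$, then $\mathfrak a$ has finite colength and
$e(\mathfrak a)\le\nu^pe(\mathfrak b)$.
\end{lem}

\begin{proof}
If the inequality failed on some arc, it would fail on every arc with the same
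sufficiently high jet, and some of these are not contained in $X$. So it holds on
all arcs, and $\mathfrak b^\nu\subset\overline{\mathfrak a}$ by the valuative
criterion (\cite{lejeune-teissier}). Thus
$e(\mathfrak a)\le e(\mathfrak b^\nu)=\nu^pe(\mathfrak b)$.
\end{proof}

\begin{thm}[Greenberg \cite{greenberg}]\label{greenberg}
For any finite system of polynomial equations over $\CC$ there is an integer
$c\ge1$ with the following property. For every $j\ge1$, each solution modulo
$s^{cj}$ with entries in $V$ is congruent modulo $s^j$ to an exact solution with
entries in $V$.
\end{thm}

\section{An ideal of small colength}\label{sect-ideal}

The equation $h$ of the image of a stable germ satisfies a {\L}ojasiewicz
inequality $|\nabla h|\ge\text{const}\cdot|h|^\vartheta$ with $\vartheta<1$. There
are only finitely many stable classes, so we can choose an integer $m=m(n)$ with
$\vartheta<1-1/m$ for all of them. This integer is fixed for the rest of the paper.

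Throughout this section $f$ is $\AA$-finite, and $F(x,u)=(f_u(x),u)$,
$u\in\CC^r$, is any unfolding which contains a stabilisation as a one-parameter
subfamily. We work with small representatives. Define
\[
\ZZ^\circ=\bigl\{(y,u,z,w)\in\CC^p\times\CC^r\times\CC\times\CC^p\ \big|\
z\ne0,\ \ z^m=G(y,u),\ \ \nabla_yG(y,u)=z^{m-1}w\bigr\},
\]
and let $\ZZ$ be its closure, with the reduced structure. The set $\ZZ^\circ$ is
an $m$-sheeted covering of $\{G\ne0\}$. Hence $\ZZ$ is an analytic space of pure
dimension $p+r$. On $\ZZ^\circ$ we have
\begin{equation}\label{normw}
|w|=|\nabla_yG|\,/\,|G|^{1-1/m}.
\end{equation}

\begin{lem}\label{boundary}
If $(y_0,u_0,0,w_0)\in\ZZ$ then $f_{u_0}$ is unstable at $y_0$.
\end{lem}

\begin{proof}
We have $y_0\in X_{u_0}$. If $f_{u_0}$ is stable at $y_0$ then $F$ is a trivial
unfolding there. So $G(y,u)=a(y,u)\,h(\psi_u(y))$ near $(y_0,u_0)$, where $a$ is a
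unit, $\psi_u$ is a family of local diffeomorphisms, and $h$ is one of the
equations used to choose $m$. The contribution of $\nabla_ya$ to $\nabla_yG$ is
$O(|G|)$, and therefore $|\nabla_yG|\ge\text{const}\cdot|G|^\vartheta$ near
$(y_0,u_0)$. By \eqref{normw}, $|w|\to\infty$ on $\ZZ^\circ$ as
$(y,u)\to(y_0,u_0)$, a contradiction.
\end{proof}

\begin{prop}\label{degree}
The origin lies in $\ZZ$ if and only if $\mu_I(f)>0$. In that case the projection
\[
\pi:(\ZZ,0)\to(\CC^r\times\CC^p,0),\qquad\pi(y,u,z,w)=(u,w),
\]
is finite, of degree $m\mu_I(f)$.
\end{prop}

\begin{proof}
Each critical point $y$ of $g_u$ outside $X_u$ gives $m$ points $(y,u,z,0)$ of
$\ZZ^\circ$. So if $\mu_I(f)>0$ then $0\in\ZZ$, by Theorem \ref{siersma}.

Now suppose $0\in\ZZ$. Near the origin, no point of $\pi^{-1}(0)$ has $z\ne0$,
since $g$ has no critical points outside $X$. A point of $\pi^{-1}(0)$ with $z=0$
has $y=0$, by Lemma \ref{boundary}. Thus $\pi$ is finite. It has a representative
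which is a branched covering with $\pi^{-1}(0)=\{0\}$.

We count the fibre over $(u,0)$, where $u\ne0$ is a small parameter value of the
stabilisation. By Lemma \ref{boundary} this fibre lies in $\ZZ^\circ$. It consists
of $m$ points over each of the critical points in Theorem \ref{siersma}. At each of
them $(y,u)$ are coordinates on $\ZZ$, and $w$ is a unit times $\nabla_yG$. So the
local degree of $\pi$ is the Milnor number of $g_u$ at $y$. Summing, we get
$\deg\pi=m\mu_I(f)$; in particular $\mu_I(f)>0$.
\end{proof}

Let $W$ be the set of points $(y,u)$ such that $f_u$ is unstable at $y$. It is the
support of the relative $T^1$ of $F$, so it is analytic and finite over $\CC^r$.
In particular the germ of $f_u$ at each point $y\in X_u$ is $\AA$-finite. Denote
its image Milnor number by $\mu_I(f_u;y)$.

\begin{lem}\label{contains}
If $\mu_I(f_u;y)>0$ then $(y,u,0,0)\in\ZZ$.
\end{lem}

\begin{proof}
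The image of $W$ in the parameter space is analytic, and is a proper subset because
$F$ contains a stabilisation. A general line through $u$ therefore gives a
stabilisation of the germ of $f_u$ at $y$. By Theorem \ref{siersma}, $(y,u,0,0)$ is
a limit of points of $\ZZ^\circ$ with $w=0$.
\end{proof}

So far Theorem \ref{weakform} has not been used. It enters in the next statement.

\begin{prop}\label{ideal}
Suppose $f$ is unstable. There is an $\mm$-primary ideal $\cc\subset\OO_p$ such
that
\begin{enumerate}
\item $\ell(\OO_p/\cc)\le m\mu_I(f)$;
\item if $(\gamma(s),u(s))$ is an arc in $(W,0)$ then $\ord_\gamma\cc\ge\ord u$;
\item if $\gamma$ is an arc not contained in $X$ then
\[
\ord_\gamma\cc\ \ge\ \ord(\nabla g\circ\gamma)-\Bigl(1-\frac1m\Bigr)\ord(g\circ\gamma).
\]
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{weakform} and Proposition \ref{degree}, $0\in\ZZ$. Let
$\mathfrak q\subset\OO_{\ZZ,0}$ be the parameter ideal generated by the components
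of $u$ and $w$. Its multiplicity is $\deg\pi=m\mu_I(f)$. Set
\[
\cc=\ker\bigl(\OO_p\to\OO_{\ZZ,0}/\overline{\mathfrak q}\bigr).
\]
Then (1) follows from Theorem \ref{mqs}. Since the elements of $\cc$ are integral
over $\mathfrak q$, every arc $(\gamma,u,z,w)$ in $(\ZZ,0)$ satisfies
\begin{equation}\label{arcineq}
\ord_\gamma\cc\ge\min(\ord u,\ord w).
\end{equation}
In (2), the arc $(\gamma,u,0,0)$ lies in $\ZZ$, by Theorem \ref{weakform} and Lemma
\ref{contains}. In (3), we may assume that the right-hand side is positive. After
replacing $s$ by $s^m$, we may also assume that $g\circ\gamma$ has an $m$'th root
$z\in V$. Put $w=(\nabla g\circ\gamma)/z^{m-1}$. Then $(\gamma,0,z,w)$ is an arc in
$(\ZZ,0)$, and $\ord w$ is the right-hand side of (3). In both cases
\eqref{arcineq} gives the result.
\end{proof}

\section{Restricting the presentation to arcs}\label{sect-arcs}

Suppose now that $f$ is $\AA$-finite and unstable. Translating the branches, we
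assume that $S$ lies on the $x_1$-axis. Let $\mathcal P$ be the space of polynomial
maps $\CC^n\to\CC^p$ of degree less than $2m$ in each variable, and let $f_t$ be a
stabilisation of $f$. We take $\cc$ to be the ideal of Proposition \ref{ideal} for
the unfolding
\[
f_u=f_t+P,\qquad u=(t,P)\in\CC\times\mathcal P.
\]

Fix an arc $\gamma$ not contained in $X$, and put $\kappa=\ord_\gamma\cc\ge1$. The
$V$-algebra $A$ and the $V$-module $E$ given by
\begin{align*}
A&=\OO_n\otimes_{\OO_p}V=\OO_{\CC^n\times\CC,\,S\times0}\big/\bigl(f(x)-\gamma(s)\bigr),\\
E&=T^1f\otimes_{\OO_p}V=A^p\big/\bigl(df\cdot A^n+V^p\cdot1\bigr)
\end{align*}
have finite length. As $V$-modules,
\[
A\cong\bigoplus_jV/(s^{a_j}),\qquad E\cong\bigoplus_jV/(s^{b_j}),
\]
with $a_1\ge a_2\ge\cdots$ and $b_1\ge b_2\ge\cdots$; both sequences are continued
by zeros. Thus $\Lambda\circ\gamma$ is equivalent to
$\operatorname{diag}(s^{a_1},\ldots,s^{a_q})$. Since Fitting ideals commute with
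base change,
\begin{equation}\label{fittords}
\ord_\gamma\Fitt_m(f_*\OO_n)=\sum_{j>m}a_j,\qquad
\ord_\gamma\Fitt_0(T^1f)=\sum_jb_j.
\end{equation}
We will bound the second sum by a multiple of $\kappa$ which is independent of $f$.
The number of terms is not bounded in terms of $n$, so we treat the small and the
large exponents separately.

\begin{lem}\label{small}
$\sum_{j>m}a_j\le m\kappa$.
\end{lem}

\begin{proof}
Put $\sigma=\sum_{j>m}a_j$ and $\rho=a_{m+1}$. We may assume $\rho\ge1$. For
$v\in\CC^p$ consider the arc $\gamma_v(s)=\gamma(s)+s^\rho v$, and write
\[
g(\gamma_v(s))=s^N\tilde g(s,v),
\]
where the polynomial $\tilde g(0,v)$ is not identically zero.

We have $\Lambda\circ\gamma_v\equiv\Lambda\circ\gamma$ modulo $s^\rho$. Apply to
$\Lambda\circ\gamma_v$ the row and column operations which diagonalise
$\Lambda\circ\gamma$. Its $j$'th row becomes divisible by $s^{\min(a_j,\rho)}$, so
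\[
N\ge\sum_j\min(a_j,\rho)=m\rho+\sigma.
\]
Differentiating with respect to $v$ gives
$s^\rho(\nabla g\circ\gamma_v)=s^N\nabla_v\tilde g$, so
$\ord(\nabla g\circ\gamma_v)\ge N-\rho$. If $\tilde g(0,v)\ne0$, then Proposition
\ref{ideal}(3) gives
\[
\ord_{\gamma_v}\cc\ \ge\ N-\rho-\Bigl(1-\frac1m\Bigr)N\ =\ \frac Nm-\rho\ \ge\ \frac\sigma m.
\]
Let $h\in\cc$ and $i<\sigma/m$. The coefficient of $s^i$ in $h(\gamma_v(s))$ is a
polynomial in $v$ which vanishes on a dense set. So it vanishes at $v=0$, and
$\kappa\ge\sigma/m$.
\end{proof}

Next we bound $b_1$. If $b_1$ is much larger than $a_{m+1}$, there is a wide gap
between two of the first $m+1$ exponents $a_j$. We will see that this singles out a
scheme of length at most $m$ along which $f$ is almost unstable. Instability along
such a scheme can be expressed by equations which do not involve $f$.

\medskip
\noindent{\bf Equations for instability.}
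For $1\le k\le m$, take as unknowns $k\times k$ matrices $M=(M_1,\ldots,M_n)$, a
column vector $\varepsilon$ and row vectors $\xi_1,\ldots,\xi_p$ of size $k$, a
point $y\in\CC^p$, and a map $P\in\mathcal P$. Consider the system
\begin{equation}\label{system}
M_iM_j=M_jM_i,\qquad P_l(M)=y_l\,\mathrm{Id},\qquad\xi_l\,\varepsilon=0,\qquad
\sum_{l=1}^p\xi_l\,\frac{\partial P_l}{\partial x_i}(M)=0,
\end{equation}
where $1\le i,j\le n$ and $1\le l\le p$, and monomials in the $M_i$ are written in
a fixed order. Let $c$ be a constant for which Theorem \ref{greenberg} holds for
each of these $m$ systems. It depends only on $n$.

\begin{lem}\label{large}
$b_1\le a_{m+1}+2cm\kappa$.
\end{lem}

\begin{proof}
We may assume $b_1>a_{m+1}$. Put $\hat a_j=\min(a_j,b_1)$. As $E$ is a quotient of
$A^p$, we have $\hat a_1=b_1$. So for some $k$ with $1\le k\le m$,
\[
d:=\hat a_k-\hat a_{k+1}\ \ge\ (b_1-a_{m+1})/m\ >\ 0,
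\]
and then $\hat a_{k+1}=a_{k+1}$. Since $\kappa\ge1$, it is enough to prove that
$d<c(\kappa+1)$. Suppose, on the contrary, that $d\ge c(\kappa+1)$.

\smallskip
\emph{An approximate solution.}
Let $A'=A/s^{\hat a_k}A$, let $J\subset A'$ be the ideal of elements killed by
$s^{a_{k+1}}$, and let $B=A'/J$. From the decomposition of $A$ we see that the
algebra $B$ is free of rank $k$ over $V/(s^d)$. There is a $V$-linear surjection
$A^p\to E\to V/(s^{\hat a_k})$. It factors through $(A')^p$ and sends $J^p$ into
$(s^d)$. It therefore induces a surjection
\[
\xi=(\xi_1,\ldots,\xi_p):B^p\to V/(s^d)
\]
which vanishes on $df\cdot B^n$ and on $V^p\cdot1$.

Choose a basis of $B$. Let $M_i$ be the matrix of multiplication by $x_i$, let
$\varepsilon$ represent $1\in B$, and regard the $\xi_l$ as row vectors. Lift all
their entries to $V$. Modulo $s$, the $\xi_l$ are not all zero, and $\varepsilon$
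is a cyclic vector for the $M_i$, because $B/sB$ is a quotient of $\CC[x]$.

Let $S'\subset S$ be the support of $B/sB$, and let $\chi_i\in V[x_i]$ be the
characteristic polynomial of $M_i$. Since $S$ lies on the $x_1$-axis, $S'$ is the
set of common zeros of the $\chi_i$ at $s=0$. By Weierstrass division, the quotient
of $\OO_{\CC^n\times\CC,\,S'\times0}$ by $(\chi_1^2,\ldots,\chi_n^2)$ is free over
$V$, with basis the monomials of degree less than $2k$ in each $x_i$. Let
$P\in\mathcal P\otimes V$ be the remainder of $f$ modulo this ideal. The $\chi_i$
vanish in $B$, by the Cayley--Hamilton theorem. Hence $P=f=\gamma$ and
$\partial P/\partial x_i=\partial f/\partial x_i$ in $B^p$. So
$(M,\varepsilon,\xi,\gamma,P)$ solves \eqref{system} modulo $s^d$.

\smallskip
\emph{An unstable perturbation.}
By Theorem \ref{greenberg} there is an exact solution
$(M',\varepsilon',\xi',\gamma',P')$ congruent to this one modulo $s^{\kappa+1}$.
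Let $\chi_i'$ be the characteristic polynomial of $M_i'$, and let $P''$ be the
remainder of $f$ modulo $(\chi_1'^{\,2},\ldots,\chi_n'^{\,2})$. Modulo
$s^{\kappa+1}$ we have $\chi_i'\equiv\chi_i$, so $P''\equiv P\equiv P'$ by
uniqueness of remainders. Thus the arc
\[
u(s)=(0,\,P'-P'')\in\CC\times\mathcal P
\]
has order at least $\kappa+1$. Near $S'\times0$,
\begin{equation}\label{agree}
f_{u(s)}=f+P'-P''\equiv P'\pmod{\chi_1'^{\,2},\ldots,\chi_n'^{\,2}}.
\end{equation}

Fix a small value of $s$. The matrices $M_i'$ commute, and their joint spectrum
$\Sigma$ is a finite set close to $S'$. Evaluation at $M'$ is a ring homomorphism
on $\OO_{\CC^n,\Sigma}$ which kills the $\chi_i'$. By \eqref{agree}, the equations
\eqref{system} remain true when $P'$ is replaced by $f_{u(s)}$. In particular
$f_{u(s)}$ maps $\Sigma$ to $\gamma'(s)$. On vector fields $v=(v_1,\ldots,v_p)$
along the germ of $f_{u(s)}$ over $\gamma'(s)$, consider the linear form
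\[
v\mapsto\sum_l\xi_l'\,v_l(M')\,\varepsilon'.
\]
It is not zero, because for small $s$ the vector $\varepsilon'$ is cyclic and
$\xi'\ne0$. It vanishes on the image of $tf_{u(s)}$ by the last equation of
\eqref{system}, and on the image of $\omega f_{u(s)}$ by the second and third.
Hence $f_{u(s)}$ is unstable at $\gamma'(s)$.

So $(\gamma',u)$ is an arc in $(W,0)$, and Proposition \ref{ideal}(2) gives
$\ord_{\gamma'}\cc\ge\kappa+1$. Since $\gamma'\equiv\gamma$ modulo $s^{\kappa+1}$,
it follows that $\ord_\gamma\cc\ge\kappa+1$. This contradicts the definition of
$\kappa$.
\end{proof}

\subsection{Proof of the main theorem}\label{sect-main}

The first inequality is Lemma \ref{lengthfitt}. The second is trivial if $f$ is
stable, so assume that it is not, and keep the notation above. Since $E$ is a
quotient of $A^p$, each $b_j$ is at most the $j$'th exponent of $A^p$, which is
$a_{\lceil j/p\rceil}$. By Lemmas \ref{small} and \ref{large},
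\[
\sum_jb_j\ \le\ pm\,b_1+p\sum_{j>m}a_j\ \le\ pm\,(m+2cm)\kappa+pm\kappa\ =\ \nu\kappa,
\]
where $\nu=pm(1+m+2cm)$ depends only on $n$. By \eqref{fittords}, this says that
$\ord_\gamma\Fitt_0(T^1f)\le\nu\ord_\gamma\cc$ for every arc $\gamma$ not contained
in $X$. Lemma \ref{valuative}, inequality \eqref{lech} and Proposition
\ref{ideal}(1) now give
\[
e\bigl(\Fitt_0(T^1f)\bigr)\ \le\ \nu^pe(\cc)\ \le\ p!\,\nu^p\,\ell(\OO_p/\cc)\ \le\
p!\,\nu^pm\,\mu_I(f).
\]
So the theorem holds with $C(n)=p!\,\nu^pm$.\qed

\medskip
The same ideal controls the higher Fitting ideals of the presentation \eqref{res}.

\begin{cor}\label{multiplicity}
If $f$ is $\AA$-finite and unstable, then
\[
e\bigl(\Fitt_m(f_*\OO_n)\bigr)\le p!\,m^{p+1}\mu_I(f)\qquad\text{and}\qquad
q(f)\le m+\bigl(p!\,m^{p+1}\mu_I(f)\bigr)^{1/p}.
\]
\end{cor}

\begin{proof}
By \eqref{fittords} and Lemmas \ref{small} and \ref{valuative}, the multiplicity is
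at most $m^pe(\cc)\le p!\,m^{p+1}\mu_I(f)$. If $q>m$ then
$\Fitt_m(f_*\OO_n)\subset\mm^{q-m}$, since the entries of $\Lambda$ lie in $\mm$.
Its multiplicity is then at least $(q-m)^p$.
\end{proof}

\begin{example}
Let $f$ parametrise $q>p$ hyperplanes through $0\in\CC^p$, any $p$ of which are
independent. Then $f$ is $\AA$-finite, and $\mu_I(f)=\binom{q-1}{p}$ by formula
\eqref{sum} below. So the exponent $1/p$ in Corollary \ref{multiplicity} is sharp.
\end{example}

A function with Milnor number $\mu$ is $(\mu+1)$-determined. For map-germs we
obtain the following counterpart.

\begin{cor}
Given $n\le14$ and $N$, there is an integer $k$ such that every $\AA$-finite germ
$f:(\CC^n,S)\to(\CC^{n+1},0)$ with $\mu_I(f)\le N$ has at most $k$ branches and is
$k$-$\AA$-determined.
\end{cor}

\begin{proof}
There are finitely many stable classes. For an unstable germ, $|S|\le q(f)$ is
bounded by Corollary \ref{multiplicity}, and $\codim f$ is bounded by the main
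theorem. The order of determinacy is bounded in terms of $n$, $|S|$ and $\codim f$
(\cite{matherIII}, \cite[Chapter 6]{book}).
\end{proof}

\begin{rem}
The constant $C(n)$ depends on the {\L}ojasiewicz exponents of the stable images
and on the Greenberg constants of the systems \eqref{system}. We have not computed
it, and the value given by the proof is certainly not optimal.
\end{rem}

\appendix
\section{Unstable germs have vanishing homology}\label{app}

Theorem \ref{weakform} is the main result of \cite{weak}. The proof in the arXiv
version of that paper infers the dimension of a section of a logarithmic
characteristic variety from the dimension of the variety itself. This seems to
require that the section meet a component of maximal dimension. Since the main
theorem depends on the statement, we give a different proof. It applies the
determinantal count of \cite{damon-mond} on a Hilbert scheme of points, using the
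logarithmic vector fields considered for surfaces in \cite{stapleton}.

Let $f$ be $\AA$-finite, and let $F(x,t)=(f_t(x),t)$ be a stabilisation. For a
constructible function $\alpha$ on $(\CC^p\times\CC,0)$, let $\varphi(\alpha)$ be
its Euler integral over the Milnor fibre of $t$, minus $\alpha(0)$. Put
\[
\alpha_k(y,t)=\binom{|f_t^{-1}(y)|}{k},\qquad\mu_k=(-1)^{p-k}\varphi(\alpha_k),
\]
where preimages are counted without multiplicity. The following lemma is a
numerical form of results of \cite{goryunov-mond} and \cite{houston}.

\begin{lem}\label{positive}
We have $\mu_k\ge0$ for $1\le k\le p$, and
\begin{equation}\label{sum}
\mu_I(f)=\sum_{k=1}^p\mu_k+\binom{|S|-1}{p}.
\end{equation}
\end{lem}

\begin{proof}
The characteristic function of the image of $F$ is
$\sum_{k\ge1}(-1)^{k-1}\alpha_k$, and $\varphi$ takes the value $(-1)^n\mu_I(f)$ on
it. So $\mu_I(f)=\sum_{k\ge1}\mu_k$. For $k>p$ the function $\alpha_k$ vanishes
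outside the origin, so $\varphi(\alpha_k)=-\binom{|S|}k$. These terms add up to the
binomial coefficient in \eqref{sum}.

Let $k\le p$. We use standard properties of perverse sheaves
(\cite[Chapter 5]{dimca}). The $k$-fold fibre power of $F$ is defined by $(k-1)p$
equations in a manifold of dimension $kn+1$. So its constant sheaf $\mathbb Q$,
shifted by $p-k+1$, lies in ${}^{\mathrm p}D^{\ge0}$. The same holds for its direct
image under the finite map to the target, and for the alternating summand
$\mathcal F_k$ of that image. The stalks of $\mathcal F_k$ have dimension
$\alpha_k$. Its support has dimension at most $p-k+1$, because $f_t$ is stable at
$y$ whenever $(y,t)\ne0$. Hence $\mathcal F_k[p-k+1]$ is perverse. The vanishing
cycles of $t$ with coefficients in $\mathcal F_k$ are supported at the origin, so
they lie in degree $p-k$ only. Their dimension is $\mu_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weakform}]
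Any unfolding can be enlarged to contain a stabilisation. So by Lemma
\ref{contains} and Proposition \ref{degree}, it suffices to find, in some unfolding
of $f$, points $(y,u)$ arbitrarily close to the origin with $\mu_I(f_u;y)>0$.

\smallskip
\emph{Reduction to corank at most $3$.}
Suppose that $f$ has corank at least $4$ at $x_0\in S$. Choose subspaces
$K\subset\ker df_{x_0}$ and $L\subset(\operatorname{im}df_{x_0})^\perp$, of
dimensions $4$ and $5$. The tensors $\sum_{i=1}^3v_i\otimes\eta_i\in K\otimes L$
form a cone of dimension $18>n$. So one of them is non-zero and satisfies the $n$
linear conditions $\sum_i\eta_i\bigl(d^2f_{x_0}(v_i,\cdot)\bigr)=0$.

Choose a $3$-dimensional $K'\subset K$ containing the $v_i$, and a $4$-dimensional
$L'\subset L$ containing the $\eta_i$. By adding an arbitrarily small linear
function of $x-x_0$ to this branch, we can make $df_{x_0}$ have kernel $K'$ and
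image $L'^\perp$. The branch then has corank $3$. It is unstable, since the
non-zero form $v\mapsto\sum_i\eta_i\bigl(dv_{x_0}(v_i)\bigr)$ vanishes on the images
of $tf$ and $\omega f$. Small translations move the other branches away from $0$.
We may therefore assume that all branches of $f$ have corank at most $3$.

\smallskip
\emph{The Hilbert scheme.}
Let $Q\subset\CC^n$ be the scheme $f^{-1}(0)$, of length $q$. Each of its local
algebras has embedding dimension $r\le3$ and is defined by at most $r+1$ equations.
Such an algebra is in the linkage class of a complete intersection. For $r\le2$
this is classical. For $r=3$, an almost complete intersection is linked to a
Gorenstein algebra (\cite{buchsbaum-eisenbud}), to which \cite{watanabe} applies.
Finite algebras in the linkage class of a complete intersection are unobstructed
and smoothable (\cite{buchweitz}, \cite{huneke-ulrich}). So $Q$ has a neighbourhood
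$\HH$ in the Hilbert scheme of $q$ points in $\CC^n$ which is smooth of dimension
$nq$, and in which the reduced schemes are dense.

Suppose $q>p$. Choose a reduced $Z\in\HH$ close to $Q$, and subtract from $f$ a
small polynomial map of bounded degree which agrees with $f$ on $Z$. The resulting
map has $q$ branches through $0$, so its image Milnor number there is positive by
Lemma \ref{positive}. From now on we assume $q\le p$, and prove that $\mu_q\ne0$.

Let $H\subset\HH\times\CC$ consist of the pairs $(Z,t)$ such that $f_t$ is constant
on the scheme $Z$. It is the zero set of a section of the bundle with fibre
$(\OO_Z/\CC)^p$, of rank $p(q-1)$. Its components therefore have dimension at least
$p-q+1$. The fibres of $f_t$ have length at most $q$, so each such $Z$ is a whole
fibre. The map $(Z,t)\mapsto(f_t(Z),t)$ is finite, and identifies
\[
H^\circ=\{(Z,t)\in H\mid Z\text{ is reduced}\}
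\]
with the set whose characteristic function is $\alpha_q$. For $(Z,t)\in H$,
Nakayama's lemma shows that
\[
df_t:\OO_Z^n\to(\OO_Z/\CC)^p
\]
is surjective if and only if $f_t$ is stable at $f_t(Z)$. This holds everywhere on
$H$ except at $(Q,0)$.

If $Q$ is reduced, then $H\cap\{t=0\}$ is a singular isolated complete intersection
of dimension $p-q$, and $\mu_q$ is its Milnor number. So $\mu_q>0$.

\smallskip
\emph{Critical points of the discriminant.}
Suppose that $Q$ is not reduced. Let $\delta$ be the determinant of the trace form
of $\OO_Z$ in a holomorphic frame. It is a function on $\HH$ which vanishes exactly
at the non-reduced schemes. A vector field $\zeta$ on the source induces a vector
field on $\HH$ whose flow preserves the ideal $(\delta)$, so $\zeta(\delta)/\delta$
is holomorphic. Its value at $Z$ depends only on $\zeta|_Z\in\OO_Z^n$. Indeed, if
$\zeta|_Z=\sum c_j(Z)\zeta_j|_Z$ in a frame given by vector fields $\zeta_j$, then
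the induced fields on $\HH$ satisfy the same relation. So on $H$ we have a map of
vector bundles
\[
\Phi:\OO_Z^n\to(\OO_Z/\CC)^p\oplus\CC,\qquad
\zeta\mapsto\bigl(df_t(\zeta),\ \zeta(\delta)/\delta\bigr).
\]

We claim that $\Phi$ is surjective at each $(Z,t)\ne(Q,0)$ with $Z$ non-reduced.
There $f_t$ is stable, and so weighted homogeneous in suitable coordinates. The
Euler field $\zeta$ of the source fixes the point $Z\in\HH$, and $df_t(\zeta)$
vanishes on $Z$. Because $\zeta$ fixes $Z$, the value of $\zeta(\delta)/\delta$ at
$Z$ does not depend on the frame used to define $\delta$. In a frame of monomials
it is, up to sign, twice the sum of their weights. This is not zero, since $Z$ is
not reduced, and the claim follows.

The set where $\Phi$ is not surjective contains $(Q,0)$, and has codimension at
most $nq-p(q-1)=p-q$ in $H$. It therefore contains a curve $\Gamma$ through
$(Q,0)$. By the claim, the rest of $\Gamma$ lies in the manifold $H^\circ$. At a
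reduced scheme, $\OO_Z^n$ is the tangent space of $\HH$. So along $\Gamma$ we have
\[
d\log\delta=\lambda\,dt\quad\text{on }TH^\circ
\]
for some function $\lambda$. Now $d\log\delta|_\Gamma$ has a pole at $(Q,0)$, while
$dt|_\Gamma$ is holomorphic. Hence $\lambda\to\infty$ at $(Q,0)$.

By Ginsburg's theorem (\cite[Theorem 3.2]{ginsburg}), the characteristic cycle of
the function $1_{H^\circ}$ on $\HH\times\CC$ is, up to sign, the effective cycle
\[
\lim_{\epsilon\to0}\bigl(T^*_{H^\circ}(\HH\times\CC)+\epsilon\,d\log\delta\bigr).
\]
Taking $\epsilon=1/\lambda$ along $\Gamma$, we see that this cycle meets the graph
of $dt$ over $(Q,0)$. It meets it at no other nearby point, since $F$ is locally a
trivial unfolding outside the origin. By the index formula for vanishing cycles
(\cite{ginsburg}, \cite[Chapter IX]{kashiwara-schapira}), $\varphi(\alpha_q)$ is, up
to sign, the multiplicity of this isolated intersection. So $\mu_q\ne0$, and
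$\mu_I(f)>0$ by Lemma \ref{positive}.
\end{proof}

\end{document}
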